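\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\forms}{\mathcal{L}}
\newcommand{\blow}{\mathcal{B}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\title[Strong factorization in dimension three]{Strong factorization in dimension three\\ and the Ore category of blow-ups}
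\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Oda's strong factorization conjecture in dimension three: two regular fans in $\R^3$ with the same support become equal after finitely many regular star subdivisions of each. Combined with Cutkosky's toroidalization theorem, this proves Hironaka's strong factorization conjecture for smooth projective threefolds in characteristic zero.

We regard the conjecture as the Ore condition in a category of subdivisions, and verify it using a height function on edges and a canonical expansion by binary forests.
\end{abstract}

\maketitle

A birational map between smooth projective surfaces is a sequence of blow-ups followed by a sequence of blow-downs. Hironaka \cite{hironaka64} asked whether the same holds in higher dimensions, with smooth centers. This is the \emph{strong factorization conjecture}. Its toric case is a question about subdividing fans, known as Oda's conjecture \cite{oda78}. We answer that question in dimension three (the terminology is recalled in Section~\ref{sec:categories}).

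\begin{introtheorem}
\label{thm:toric}
Let $T$ and $T'$ be regular fans in $\R^3$ with the same support. There is a fan that can be obtained from $T$, and also from $T'$, by a finite sequence of regular star subdivisions.
\end{introtheorem}

Thus every proper equivariant birational map between smooth toric threefolds is a sequence of blow-ups followed by a sequence of blow-downs, all centers being closures of orbits. The proof is elementary and applies to cone complexes as well as to fans. Cutkosky \cite{cutkosky07} showed that birational morphisms of threefolds can be made toroidal, which reduces Hironaka's question for threefolds to Oda's. We therefore obtain:

\begin{introtheorem}
\label{thm:threefolds}
Let $\varphi \colon X \dashrightarrow Y$ be a birational map between smooth projective threefolds over an algebraically closed field of characteristic zero. There are a smooth projective threefold $Z$ and morphisms $f \colon Z \to X$ and $g \colon Z \to Y$, each a composition of blow-ups of points and smooth curves, such that $\varphi = gf^{-1}$.
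\end{introtheorem}

To our knowledge both conjectures were open in every dimension above two. \emph{Weak} factorization, where blow-ups and blow-downs may come in any order, is due to Danilov \cite{danilov83} and Ewald \cite{ewald87} for toric threefolds, to Morelli \cite{morelli96} and W\l odarczyk \cite{wlodarczyk97} for toric varieties, and to \cite{akmw02,wlodarczyk03} in general. Proofs of Oda's conjecture were proposed in \cite{morelli96,amr99} but contain a gap, see \cite{matsuki00}. Strong factorization is known locally along a valuation \cite{christensen81,cutkosky99,karu05}, and Da Silva and Karu \cite{dasilva11} gave an algorithm for the toric case whose termination they conjectured. The closest global result is that of Adiprasito and Pak \cite{adiprasito24}. They find common stellar subdivisions in all dimensions, but subdivide at arbitrary rational points, which corresponds to weighted blow-ups and singular intermediate varieties. We do not use any of these factorization results.

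Our phrasing of the conjecture as an Ore condition follows Witzel's work on Thompson's groups \cite{witzel19}. There subdivisions are the morphisms of an Ore category. In the category of binary forests, common multiples exist because a leaf can be split in only one way. A triangle can be split in three ways, and this is the difficulty in Oda's conjecture. We remove the choice by always splitting the side that is widest as seen from a fixed lattice point $p$. The resulting expansion $\Delta_\varepsilon$ is again described by a binary forest. It resembles Witzel's Garside map, although it is not one in the technical sense. The point $p$ also gives a height on edges, the \emph{index}. We show that two fans can be made to agree along their edges of largest index without creating further edges of that index, and then induct. In the language of \cite{witzel19} the outcome is:

\begin{introtheorem}
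\label{thm:ore}
Over an algebraically closed field of characteristic zero, let $\blow$ be the category of smooth projective threefolds whose morphisms are the compositions of isomorphisms and blow-ups of points and smooth curves. Then $\blow$ is right-Ore and $\pi_1(\blow,X) = \Bir(X)$ for every object $X$.
\end{introtheorem}

Several ingredients have precedents. The index is a case of Morelli's $\pi$-multiplicity, and reducing the coordinates of a fixed vector by splitting edges is the method of \cite{christensen81,karu05}. The weights in Lemma~\ref{lem:weights} go back to De Concini and Procesi \cite{deconcini85}. The rule defining $\Delta_\varepsilon$ is a variant of longest-edge bisection \cite{rivara84}. Proceeding one region at a time is also a feature of \cite{adiprasito24}.

Section~\ref{sec:categories} collects general facts about subdivisions. The index and the expansion $\Delta_\varepsilon$ are introduced in Section~\ref{sec:height}. Section~\ref{sec:step} contains the inductive step and Section~\ref{sec:base} the base of the induction; they can be read independently. The three theorems are proved in Section~\ref{sec:factorization}.

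\section{Categories of subdivisions}
\label{sec:categories}

\subsection{Blow-ups}

A \emph{cone complex} is a finite complex of strictly convex rational polyhedral cones with integral structure, in the sense of \cite[Chapter~II]{kkms73}. Fans are examples. All our complexes have dimension at most three. A complex is \emph{regular} if each cone is spanned by a basis of its lattice. We picture regular complexes projectively. The primitive generators of the rays are the \emph{vertices}, the two-dimensional cones $xy$ are the \emph{edges}, and the three-dimensional cones $xyz$ are the \emph{triangles}.

To \emph{split} an edge $xy$ is to replace it by its \emph{halves} $x(x+y)$ and $(x+y)y$, and to divide every triangle $xyz$ into two along the \emph{new edge} $(x+y)z$. To \emph{star} a triangle $xyz$ is to divide it into three triangles with common vertex $x+y+z$. These two operations are the \emph{regular star subdivisions}. A \emph{blow-up} of a regular complex $T$ is the result of a finite, possibly empty, sequence of them.

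The regular subdivisions of a given complex are the objects of a category that has one morphism $T \leftarrow T'$ whenever $T'$ is a blow-up of $T$. Common right-multiples in this category are common blow-ups.

\subsection{Subdivisions of an edge}

The \emph{descendants} of an edge are the edge itself, its halves, their halves, and so on. They form a binary tree. The following facts are classical.

\begin{lemma}
\label{lem:farey}
Let $e$ be a regular two-dimensional cone.
\begin{enumerate}
\item The regular two-dimensional cones contained in $e$ are its descendants.
\item Any two regular subdivisions of $e$ have a common blow-up.
\item If $e'$ is another regular two-dimensional cone, $e \cap e'$ is two-dimensional, and $e \cup e'$ lies in a strictly convex rational cone, then one of $e$ and $e'$ is a descendant of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'y'$ be properly contained in $e = xy$. If $x+y$ were interior to $x'y'$, it would be a combination of $x'$ and $y'$ with positive integer coefficients, which forces $\{x',y'\} = \{x,y\}$. So $x'y'$ lies in a half of $e$. Passing to the basis of that half lowers the sum of the coordinates of $x'+y'$, and (1) follows by induction. Hence regular subdivisions of $e$ correspond to finite rooted binary trees, and the union of two trees gives (2). For (3), note that a strictly convex rational cone in a plane is contained in a regular one, and apply (1).
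\end{proof}

\subsection{Cutting along a plane}

Let $T$ be a regular fan in $\R^3$ and let $m$ be a non-zero integral linear form. An edge $xy$ \emph{crosses} $m$ if $m(x)m(y) < 0$. Its \emph{weight} is then $\abs{m(x) - m(y)}$, which is at least $2$. We call $T$ \emph{adapted} to $m$ if no edge crosses $m$. In that case every cone lies on one side of $\ker m$, and the part of the support lying in $\ker m$ is a union of cones. Blow-ups of an adapted fan are adapted.

\begin{lemma}
\label{lem:weights}
Let $d$ be the largest weight of a crossing edge of $T$. If any crossing edge is split, then all crossing edges that are created have weight less than $d$. In particular, $T$ has a blow-up that is adapted to $m$.
\end{lemma}

\begin{proof}
Suppose that $xy$ is split, where $m(x) > 0 > m(y)$. Then $m(y) < m(x+y) < m(x)$. An edge that is created has the form $(x+y)z$, where $z$ is $x$, or $y$, or the third vertex of a triangle containing $xy$. If $m(z) > 0 > m(x+y)$, its weight is less than that of the crossing edge $yz$. If $m(z) < 0 < m(x+y)$, its weight is less than that of $xz$. The last claim follows by repeatedly splitting an edge of largest weight.
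\end{proof}

\subsection{Gluing}

The next lemma allows us to disregard a part on which two complexes already agree.

\begin{lemma}
\label{lem:gluing}
Let $T$ and $T'$ be regular fans with the same support, or regular subdivisions of the same cone complex. Let $R$ be a set of triangles that belong to both. Let $U$ be a union of triangles of $T$, and also of $T'$, that contains no triangle of $R$. If the restrictions $T|_U$ and $T'|_U$ have a common blow-up, then $T$ and $T'$ have blow-ups that agree on $U$ and on every triangle of $R$.
\end{lemma}

\begin{proof}
Star every triangle of $R$, in both complexes. This changes nothing in $U$. Each of the resulting small triangles is spanned by a side $e$ of a triangle of $R$ and a vertex $c$ outside $U$.

Now carry out in $T$ and in $T'$ the two sequences of star subdivisions that lead to the common blow-up on $U$. A small triangle is affected only when $e \subseteq U$ and a descendant of $e$ is split. At every stage its subdivision is therefore the join of $c$ with the current subdivision of $e$. The final subdivisions of $e$ agree, so the final subdivisions of the small triangle agree as well.
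\end{proof}

\section{A height function and a canonical expansion}
\label{sec:height}

In Sections~\ref{sec:height} to~\ref{sec:base} all cones lie in the octant $\R^3_{\ge 0}$. A \emph{region} is a finite union of three-dimensional rational cones in the octant. A \emph{triangulation} of a region is a regular fan having it as support.

\subsection{Index and width}

Put $p = (1,-1,0)$. The projection $v \mapsto \bar{v} = (v_1+v_2,v_3)$ maps $\Z^3$ onto $\Z^2$ with kernel $\Z p$, and maps the octant onto the quadrant. Let $h(v) = v_1+v_2+v_3$, and let $t(v) = v_3/h(v)$ for $v \ne 0$ in the octant. The \emph{index} and the \emph{width} of an edge are
\begin{align*}
\ind(xy) &= \abs{\det(x,y,p)} = \abs{\det(\bar{x},\bar{y})},\\
\wid(xy) &= \abs{t(x) - t(y)} = \frac{\ind(xy)}{h(x)h(y)}.
\end{align*}
If $m$ is a primitive integral form vanishing on $xy$, then $\ind(xy) = \abs{m(p)}$. So the index depends only on the plane spanned by the edge. Edges of index $0$ are called \emph{vertical}. The formula for the width shows:

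\begin{observation}
\label{obs:finite}
For any $a$ and any $\varepsilon > 0$, only finitely many edges in the octant have index at most $a$ and width at least $\varepsilon$.
\end{observation}

For a triangle $xyz$ we write $m_x,m_y,m_z$ for the basis dual to $x,y,z$, and
\[
p = p_x x + p_y y + p_z z.
\]
Thus $p_x = m_x(p)$ and $\ind(yz) = \abs{p_x}$, and similarly for the other sides. The integers $p_x,p_y,p_z$ have no common factor. From $h(p) = p_3 = 0$ we get
\begin{equation}
\label{eq:dependence}
\sum_{v \in \{x,y,z\}} p_v h(v) = 0 \qquad\text{and}\qquad \sum_{v \in \{x,y,z\}} p_v h(v)\, t(v) = 0.
\end{equation}
In particular, one of the three coordinates is positive and one is negative. When $xy$ is split, the new edge lies in the kernel of $m_x - m_y$, so
\begin{equation}
\label{eq:new_index}
\ind\big((x+y)z\big) = \abs{p_x - p_y}.
\end{equation}

Fix a total order $\prec$ on the set of all edges in the octant that compares them first by width and, for equal widths, by index. Remaining ties are broken arbitrarily, once and for all. The word \emph{largest} will refer to this order when it is applied to edges.

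\begin{lemma}
\label{lem:largest}
Let $xyz$ be a triangle.
\begin{enumerate}
\item If $p_xp_z > 0$ then $\wid(xz) > \wid(xy)$.
\item If $xy$ is the largest side, then $p_z \ne 0$, $p_xp_z \le 0$ and $p_yp_z \le 0$.
\item Suppose that all sides have index at most $a$, where $a \ge 2$, that $xy$ is not vertical, and that $\abs{p_x - p_y} \ge a$. Choose $q = \pm p$ so that its coordinates satisfy $q_x \ge 0 \ge q_y$. Then $xz \succ xy$ if $q_z > 0$, and $yz \succ xy$ if $q_z < 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the coordinate $p_y$ has the opposite sign. So $xz$ is not vertical, and by \eqref{eq:dependence} the number $t(y)$ lies strictly between $t(x)$ and $t(z)$.

A triangle has a non-vertical side, so its largest side is not vertical. Hence (2) follows from (1).

In (3) the sign can be chosen as stated, because $p_x$ and $p_y$ cannot both be positive or both be negative. By symmetry assume $q_z > 0$. If $q_x > 0$ we apply (1). If $q_x = 0$ then $q_y = -a$, and \eqref{eq:dependence} gives $t(y) = t(z)$. So $xz$ and $xy$ have the same width. Moreover $q_z$ is prime to $a$, so $\ind(xy) = q_z < a = \ind(xz)$.
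\end{proof}

\subsection{The expansion $\Delta_\varepsilon$}

Let $T$ be a triangulation of a region and let $\varepsilon > 0$. As long as there is an edge of width at least $\varepsilon$, split the largest edge. We call this process the \emph{run} of $T$.

\begin{proposition}
\label{prop:run}
Suppose that all edges of $T$ have index at most $a$.
\begin{enumerate}
\item All edges that occur in the run have index at most $a$. If $a \ge 2$, those of index $a$ are descendants of edges of $T$.
\item The run ends, with a blow-up $\Delta_\varepsilon T$ of $T$. An edge occurring in the run is split if and only if its width is at least $\varepsilon$.
\item If a triangle $\tau$ occurs in the run, then the restriction of $\Delta_\varepsilon T$ to $\tau$ depends only on $\tau$ and $\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
When an edge $xy$ is split, it is the largest side of each triangle $xyz$ containing it. By Lemma~\ref{lem:largest}(2) the coordinates $p_x$ and $p_y$ do not have opposite signs, so \eqref{eq:new_index} is at most $a$. If $a \ge 2$ it is less than $a$, by Lemma~\ref{lem:largest}(3). This proves (1). An edge that has been split never reappears, so (2) follows from Observation~\ref{obs:finite}.

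If the largest side of $\tau$ has width less than $\varepsilon$, then $\tau$ survives to the end. Otherwise one of its sides is split, and the first side to be split is the largest. The same applies to the two resulting triangles, and (3) follows by induction.
\end{proof}

Thus the morphism $T \leftarrow \Delta_\varepsilon T$ is given by a binary forest with one tree for each triangle of $T$, and each tree is determined by its root.

\section{Edges of largest index}
\label{sec:step}

Throughout this section $a \ge 2$. Our goal is the following statement.

\begin{theorem}
\label{thm:step}
Let $T$ and $T'$ be triangulations of the same region whose edges have index at most $a$. They have blow-ups whose edges have index at most $a$ and in which the triangles having a side of index $a$ are the same.
\end{theorem}

We first arrange that the edges of index $a$ cover the same set in both triangulations. Then we apply $\Delta_\varepsilon$.

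\subsection{Cutting with controlled index}

Each edge of index $a$ in $T$ or $T'$ is annihilated by a unique integral form $m$ with $m(p) = a$. Let $\forms$ be the set of integral forms in the convex hull of these forms. It is finite, all its members take the value $a$ on $p$, and it contains every integral form on a segment between two of its members.

Call an edge \emph{admissible} if it has index less than $a$, or has index $a$ and is annihilated by a member of $\forms$. A triangulation is admissible if all its edges are; thus $T$ and $T'$ are admissible. Halves of admissible edges are admissible.

\begin{lemma}
\label{lem:obstruction}
Let $m \in \forms$, let $xyz$ be a triangle with admissible sides, and suppose that $xy$ crosses $m$. If the new edge $(x+y)z$ is not admissible, then one of the following holds.
\begin{enumerate}
\item The edge $xy$ is not vertical, and the triangle has a larger side that crosses $m$.
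\item The edge $xy$ is vertical of weight $2$, and the triangle has a non-vertical side that crosses $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m = c_xm_x + c_ym_y + c_zm_z$, so that $c_v = m(v)$, and name the vertices so that $c_x \ge 1$ and $c_y \le -1$. By \eqref{eq:new_index} we have $\abs{p_x - p_y} \ge a$. Choose $q = \pm p$ with $q_x \ge 0 \ge q_y$. Then
\begin{equation}
\label{eq:key}
c_xq_x + c_yq_y \;\ge\; q_x - q_y \;\ge\; a \;\ge\; m(q) = c_xq_x + c_yq_y + c_zq_z,
\end{equation}
and therefore $c_zq_z \le 0$.

Suppose that $c_zq_z < 0$. Then $xy$ is not vertical. If $q_z > 0$ then $c_z < 0$, so $xz$ crosses $m$. If $q_z < 0$ then $c_z > 0$, so $yz$ crosses $m$. In both cases Lemma~\ref{lem:largest}(3) says that this side is larger than $xy$, and (1) holds.

Now suppose that $c_zq_z = 0$, so that equality holds throughout \eqref{eq:key}. Then $q = p$ and
\[
p_x - p_y = a, \qquad (c_x - 1)p_x = 0, \qquad (c_y+1)p_y = 0.
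\]
The new edge has index $a$ and is annihilated by $m_x - m_y$. Since it is not admissible, $m_x - m_y \notin \forms$. We claim that $c_z \ne 0$. Otherwise one of three cases occurs.
\begin{itemize}
\item If $p_x$ and $p_y$ are non-zero, then $m_x - m_y = m$.
\item If $p_y = 0$, then $p_x = a$ and $m = m_x + c_ym_y$. The side $yz$ is admissible of index $a$, so $m_x \in \forms$. The form $m_x - m_y$ lies on the segment from $m_x$ to $m$.
\item If $p_x = 0$, then in the same way $-m_y \in \forms$ and $m = c_xm_x - m_y$. The form $m_x - m_y$ lies on the segment from $-m_y$ to $m$.
\end{itemize}
Each case gives $m_x - m_y \in \forms$, which proves the claim.

It follows that $p_z = 0$, so $xy$ is vertical and $p_x$ and $p_y$ are non-zero. Hence $c_x = 1$ and $c_y = -1$, and the sides $xz$ and $yz$ are not vertical. Since $c_z \ne 0$, one of them crosses $m$, and (2) holds.
\end{proof}

\begin{proposition}
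\label{prop:cut}
Let $m \in \forms$. Every admissible triangulation has an admissible blow-up that is adapted to $m$.
\end{proposition}

\begin{proof}
Let $d$ be the largest weight of a crossing edge. We show that some edge of weight $d$ can be split by a sequence of splits of crossing edges that preserves admissibility. By Lemma~\ref{lem:weights} such a sequence lowers the number of edges of weight $d$ and creates none of greater weight. The proposition then follows by induction on $d$ and on that number.

Assume first that there is a non-vertical edge $e$ of weight $d$. As long as $e$ has not been split, split the largest crossing edge. This edge has width at least $\wid(e) > 0$, so neither alternative of Lemma~\ref{lem:obstruction} applies to it, in any triangle containing it. Hence admissibility is preserved. By Observation~\ref{obs:finite} only finitely many such steps are possible, so $e$ is eventually split.

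Assume now that all edges of weight $d$ are vertical, and split one of them. Alternative (1) does not apply to it. Alternative (2) would give $d = 2$ and a non-vertical crossing edge, whose weight would then also be $d$. So admissibility is again preserved.
\end{proof}

\subsection{Matching the adjacent triangles}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Applying Proposition~\ref{prop:cut} repeatedly, we may assume that $T$ and $T'$ are admissible and adapted to every member of $\forms$. An edge of index $a$ in one of them lies in $\ker m$ for some $m \in \forms$. It is therefore covered by edges of the other one that lie in the same plane, and these also have index $a$. So the union $\Lambda$ of the edges of index $a$ is the same for $T$ and $T'$.

Choose $\varepsilon > 0$ at most the width of every edge of index $a$ in $T$ and $T'$. By Proposition~\ref{prop:run}(1), at every stage of both runs the edges have index at most $a$, and those of index $a$ have union $\Lambda$. Let $\tau$ be a triangle of $\Delta_\varepsilon T$ with a side of index $a$. By symmetry it suffices to show that $\tau$ belongs to $\Delta_\varepsilon T'$.

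Pick a point $\xi$ on that side which spans an irrational ray. It is interior to an edge of index $a$ of $T$ and to one of $T'$. These two edges lie in the unique rational plane containing $\xi$. By Lemma~\ref{lem:farey}(3) one of them, say $xy$, is a descendant of the other. Since $xy$ and the edges containing it have width at least $\varepsilon$, the edge $xy$ occurs and is split in both runs.

Consider the two runs just before $xy$ is split. Let $xyz$ and $xyz'$ be the triangles on $xy$ that lie on the same side as $\tau$, in the run of $T$ and of $T'$ respectively. We claim that $z = z'$.

We have $z' = z + \alpha x + \beta y$ with $\alpha,\beta \in \Z$. If $p$ has coordinates $(p_x,p_y,p_z)$ with respect to $x,y,z$, then its coordinates with respect to $x,y,z'$ are
\[
(p_x - \alpha p_z,\; p_y - \beta p_z,\; p_z), \qquad\text{where } \abs{p_z} = a.
\]
The edge $xy$ is the largest side of both triangles. By Lemma~\ref{lem:largest}(2) and the bound on indices, the first two coordinates lie in the closed interval between $0$ and $-p_z$ in both cases. So if $\alpha \ne 0$, then $\alpha = \pm 1$ and $a$ divides $p_x$, and likewise for $\beta$ and $p_y$. As $a \ge 2$ and the coordinates have no common factor, $\alpha$ or $\beta$ vanishes.

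Suppose that $z \ne z'$. After interchanging $x$ with $y$, or the two runs, if necessary, we have $z' = z + x$ and $p_x = 0$. Then the edge $yz'$ has index $\abs{p_x - p_z} = a$, so it lies in $\Lambda$. But it passes through the interior of $xyz$. This is impossible, since $\Lambda$ is a union of edges of the triangulation containing $xyz$. The claim follows.

So the triangle $xyz$ occurs in both runs. By Proposition~\ref{prop:run}(3), the triangulations $\Delta_\varepsilon T$ and $\Delta_\varepsilon T'$ agree on it. The triangles $\tau$ and $xyz$ overlap near $\xi$, so $\tau$ is a triangle of this common restriction.
\end{proof}

\section{Index one}
\label{sec:base}

When $a = 1$ the expansion $\Delta_\varepsilon$ does create new edges of index $a$, so a different argument is needed. We reduce to a problem about lattice paths.

\subsection{Staircases}

Let $u,v,p$ be a basis of $\Z^3$, and put $u_i = u + ip$ and $v_j = v + jp$. A path in $\Z^2$ with steps $(1,0)$ and $(0,1)$ describes a regular fan, which we call a \emph{staircase} for $(u,v)$. A point $(i,j)$ of the path stands for the edge $u_iv_j$, called a \emph{rung}. A step from $(i,j)$ to $(i+1,j)$ stands for the triangle $u_iu_{i+1}v_j$, and a step from $(i,j)$ to $(i,j+1)$ for the triangle $u_iv_jv_{j+1}$. The rungs are the non-vertical edges of the staircase.

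\begin{lemma}
\label{lem:staircase}
Two staircases with the same first and last rungs have a common blow-up, which can be reached from both by splitting only non-vertical edges.
\end{lemma}

\begin{proof}
Let the paths run from $(i_0,j_0)$ to $(i_1,j_1)$. For $i_0 \le i < i_1$ let $A(i)$ be the second coordinate at which the first path steps from $i$ to $i+1$. For $j_0 \le j < j_1$ let $B(j)$ be the first coordinate at which it steps from $j$ to $j+1$. The function $A$ is non-decreasing, and
\begin{equation}
\label{eq:inverse}
B(j) = i_0 + \#\{i \mid A(i) \le j\}.
\end{equation}
Define $A'$ and $B'$ from the second path. The \emph{distance} $D$ of the two staircases is the maximum of all the numbers $\abs{A(i) - A'(i)}$ and $\abs{B(j) - B'(j)}$. We induct on $D$. If $D = 0$ the paths are equal, so let $D \ge 1$.

Split every rung of the first staircase once. The rung $u_iv_j$ acquires the vertex $s_{i+j}$, where $s_k = u + v + kp$. A triangle $u_iu_{i+1}v_j$ is divided into the triangle $s_{i+j}s_{i+j+1}v_j$ and the quadrilateral $u_iu_{i+1}s_{i+j+1}s_{i+j}$ with one of its diagonals. The diagonal is $u_{i+1}s_{i+j}$ if $u_iv_j$ is split before $u_{i+1}v_j$, and is $u_is_{i+j+1}$ otherwise. The triangles $u_iv_jv_{j+1}$ behave symmetrically. Since the rungs are arranged in a line, we may prescribe for each consecutive pair which of the two is split first.

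The result is the union of a staircase for $(u,u+v)$ and a staircase for $(u+v,v)$, which meet along vertical edges. Their first and last rungs depend only on those of the original. The function $A$ of the former is
\[
\hat{A}(i) = A(i) + i + \delta(i),
\]
where the $\delta(i) \in \{0,1\}$ can be chosen freely. Treat the second staircase in the same way, and choose
\[
(\delta(i),\delta'(i)) =
\begin{cases}
(1,0) & \text{if } A(i) < A'(i),\\
(0,1) & \text{if } A(i) > A'(i),\\
(0,0) & \text{if } A(i) = A'(i).
\end{cases}
\]
Then $\abs{\hat{A}(i) - \hat{A}'(i)} \le D-1$ for all $i$.

Let $\hat{B}$ and $\hat{B}'$ be the other functions of the two staircases for $(u,u+v)$, and suppose that $\hat{B}(j) - \hat{B}'(j) = k > 0$. By \eqref{eq:inverse} there are $k$ consecutive values of $i$ with $\hat{A}(i) \le j < \hat{A}'(i)$. For these we must have $A(i) < A'(i)$, so $\hat{A}(i) = A(i) + i + 1$ is strictly increasing on them. The smallest of them thus satisfies $\hat{A}(i) \le j - k + 1$ and $\hat{A}'(i) \ge j+1$. This gives $k \le D-1$. The case of a negative difference is symmetric, so the two staircases for $(u,u+v)$ have distance at most $D-1$.

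The choices made so far concern only the steps $(1,0)$. Making the symmetric choices for the steps $(0,1)$, we arrange that the two staircases for $(u+v,v)$ have distance at most $D-1$ as well. Apply the induction hypothesis to both pairs. The two applications do not interfere, because no vertical edge is split.
\end{proof}

\subsection{Reduction to staircases}

\begin{proposition}
\label{prop:base}
Two triangulations $T$ and $T'$ of a region $U$ whose edges have index at most $1$ have a common blow-up.
\end{proposition}

\begin{proof}
An edge of index $1$ projects onto a regular cone in the quadrant, its \emph{shadow}. By Lemma~\ref{lem:farey}(1) the shadow is a descendant of the quadrant. Since $t(v)$ depends only on $\bar{v}$, we may speak of the width of such a descendant. Choose $\varepsilon > 0$ at most the width of every non-vertical edge of $T$ and $T'$. Let $\mathcal{I}$ be the set of descendants of the quadrant that have width less than $\varepsilon$ while their parent has width at least $\varepsilon$. Its members have disjoint interiors.

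Let $xy$ be the largest side of a triangle $xyz$ whose sides have index at most $1$. Lemma~\ref{lem:largest}(2) and the relation $p_x\bar{x} + p_y\bar{y} + p_z\bar{z} = 0$ show that
\begin{equation}
\label{eq:apex}
\bar{z} \in \{\bar{x},\ \bar{y},\ \bar{x} + \bar{y}\}.
\end{equation}
So when $xy$ is split, each non-vertical edge that is created has a half of the shadow of $xy$ as its shadow. It follows that all non-vertical edges of $\Delta_\varepsilon T$ have their shadow in $\mathcal{I}$.

In a triangle of $\Delta_\varepsilon T$ the case $\bar{z} = \bar{x} + \bar{y}$ of \eqref{eq:apex} is therefore impossible. Hence each triangle projects onto a member of $\mathcal{I}$. If that member is spanned by the basis $\bar{u},\bar{v}$, with lifts $u,v \in \Z^3$, the triangle has the form $u_iu_{i+1}v_j$ or $u_iv_jv_{j+1}$.

Such a triangle meets the affine line $u + v + \R p$ in the segment from $u+v+(i+j)p$ to $u+v+(i+j+1)p$. Triangles whose segments are adjacent share a rung. So the triangles over this member of $\mathcal{I}$ form staircases, one for each component of $U \cap (u + v + \R p)$. The first and last rungs of such a staircase lie in the boundary of $U$, and are determined by $U$ and the component.

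The same description applies to $\Delta_\varepsilon T'$. Thus the two triangulations are divided into corresponding staircases with the same first and last rungs. Distinct staircases share no non-vertical edge, so we can apply Lemma~\ref{lem:staircase} to each corresponding pair separately.
\end{proof}

\section{Strong factorization}
\label{sec:factorization}

\subsection{Fans and cone complexes}

\begin{proposition}
\label{prop:local}
Any two triangulations of a region have a common blow-up.
\end{proposition}

\begin{proof}
We induct on an upper bound $a \ge 1$ for the indices of all edges of the two triangulations. The case $a = 1$ is Proposition~\ref{prop:base}. If $a \ge 2$, we may assume by Theorem~\ref{thm:step} that both have the same set $R$ of triangles with a side of index $a$. The remaining triangles cover the same region $U$ in both, and their sides have index at most $a-1$. By induction the restrictions to $U$ have a common blow-up. Lemma~\ref{lem:gluing} finishes the proof.
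\end{proof}

\begin{theorem}
\label{thm:complexes}
Let $\Sigma$ be a regular cone complex of dimension at most three. Any two regular subdivisions of $\Sigma$ have a common blow-up.
\end{theorem}

\begin{proof}
Let $\sigma_1,\ldots,\sigma_r$ be the triangles of $\Sigma$, and suppose that the two subdivisions agree on $\sigma_1,\ldots,\sigma_{k-1}$. Identifying $\sigma_k$ with the octant, we see from Proposition~\ref{prop:local} that their restrictions to $\sigma_k$ have a common blow-up. By Lemma~\ref{lem:gluing} they have blow-ups that agree on $\sigma_1,\ldots,\sigma_k$. This may change both of them on the later triangles, which is harmless because Proposition~\ref{prop:local} applies to arbitrary triangulations. After $r$ steps they agree on all triangles of $\Sigma$. Edges of $\Sigma$ that lie in no triangle are dealt with by Lemma~\ref{lem:farey}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
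Choose finitely many integral forms such that every cone of $T$ is an intersection of half-spaces $\{m \ge 0\}$ defined by them. By Lemma~\ref{lem:weights} we may replace $T'$ by a blow-up that is adapted to all of these forms. A cone of $T'$ then lies in any cone of $T$ that contains one of its relative interior points. So $T'$ is a subdivision of $T$, and Theorem~\ref{thm:complexes} applies with $\Sigma = T$.
\end{proof}

\subsection{Threefolds}

We work over an algebraically closed field of characteristic zero and use three known results.
\begin{enumerate}
\item (Hironaka \cite{hironaka64}.) If $X \dashrightarrow Y$ is a birational map of smooth projective varieties, there is a composition $X' \to X$ of blow-ups along smooth centers such that the induced map $X' \to Y$ is a morphism.
\item (Cutkosky \cite{cutkosky07}.) Let $X' \to Y$ be a birational morphism of smooth projective threefolds. There are compositions $X_1 \to X'$ and $Y_1 \to Y$ of blow-ups of points and smooth curves, and a simple normal crossing divisor $E$ on $Y_1$, with the following properties. The induced map $X_1 \to Y_1$ is a morphism, the preimage of $E$ is a simple normal crossing divisor, and the morphism is toroidal with respect to these two divisors.
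\item (\cite[Chapter~II]{kkms73}, see also \cite[Section~1]{akmw02}.) A smooth variety with a simple normal crossing divisor has a regular cone complex $\Sigma$. The proper birational toroidal morphisms to it correspond, up to isomorphism, to the subdivisions of $\Sigma$. The source is smooth if and only if the subdivision is regular, and a regular star subdivision corresponds to blowing up the closure of a stratum.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
By (1) and (2) we may replace $\varphi$ by a toroidal birational morphism $X_1 \to Y_1$. By (3) it corresponds to a regular subdivision $T$ of the cone complex $\Sigma$ of $(Y_1,E)$. Theorem~\ref{thm:complexes} provides a common blow-up of $T$ and $\Sigma$. The corresponding variety $Z$ is obtained both from $X_1$ and from $Y_1$ by successively blowing up closures of strata, which are points or smooth curves.
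\end{proof}

\subsection{The category of blow-ups}

As in \cite{witzel19}, a category is \emph{right-Ore} if it is cancellative and any two morphisms with the same target have a common right-multiple. Every morphism of its enveloping groupoid then has the form $gf^{-1}$, and $\pi_1$ denotes a vertex group of that groupoid.

\begin{proof}[Proof of Theorem~\ref{thm:ore}]
The category $\blow$ is cancellative because it is contained in the groupoid of birational maps. Let $f_1 \colon X_1 \to X$ and $f_2 \colon X_2 \to X$ be morphisms of $\blow$. Theorem~\ref{thm:threefolds}, applied to $f_2^{-1}f_1$, gives morphisms $g_1,g_2$ of $\blow$ with $f_1g_1 = f_2g_2$. So $\blow$ is right-Ore. The natural homomorphism $\pi_1(\blow,X) \to \Bir(X)$ is surjective by Theorem~\ref{thm:threefolds}. It is injective because $gf^{-1}$ is the identity map only if $g = f$.
\end{proof}

In particular, the smooth projective models of the function field of $X$, ordered by iterated smooth blow-up, form a directed poset. Its realization is the space $\abs{P}$ of \cite[Section~3.1]{witzel19}. It is contractible, and $\Bir(X)$ acts on it with the groups $\Aut(Y)$ of the models $Y$ as vertex stabilizers.

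\begin{remark}
We make no claim in dimension four or higher, nor about the termination of the algorithm in \cite{dasilva11}. The dimension enters through Lemma~\ref{lem:largest}(2). Seen from $p$, a triangle collapses to a segment, and $p$ never has coordinates of opposite signs at the ends of the widest side. One dimension higher, a simplex can project to a quadrilateral whose longest segment is a side rather than a diagonal. The coordinates of $p$ at its ends then have opposite signs, and splitting it can raise the index.
\end{remark}

\end{document}
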